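\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{coro}{Corollary}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}

\title[Herman's conjecture on KAM tori]{Herman's conjecture on KAM tori holds exactly up to three degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a real analytic Hamiltonian in three degrees of freedom, KAM tori have Lebesgue density one at every KAM torus and at every Diophantine elliptic equilibrium. No non-degeneracy condition is needed.

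For every $d\geq 4$ and every non-resonant $\om\in\R^d$, we construct a real analytic Hamiltonian with an invariant Lagrangian torus of frequency $\om$ such that almost every orbit leaves a fixed neighborhood of the torus. Herman's conjecture on the accumulation of a KAM torus by a positive measure of KAM tori is therefore true if and only if $d\leq 3$.
\end{abstract}

\maketitle

\section*{Introduction}

An invariant torus or an equilibrium of a Hamiltonian flow is called {\it KAM stable} if the proportion of its $\rho$-neighborhood that is filled by KAM tori tends to one as $\rho\to0$. By a {\it KAM torus} we mean a real analytic invariant Lagrangian torus on which the flow is analytically conjugate to a translation flow with a Diophantine frequency vector. A vector $\om\in\R^d$ is Diophantine if it belongs to one of the sets
$$\DC(\kappa,\tau)=\{\om : |\nu\cdot\om|\geq\kappa|\nu|^{-\tau}\ \text{ for all }\nu\in\Z^d\setminus\{0\}\},\qquad \kappa,\tau>0 .$$

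The goal of this paper is to decide for which numbers of degrees of freedom an analytic KAM torus is automatically KAM stable.

\medskip

Let $\T=\R/2\pi\Z$. Near an analytic invariant Lagrangian torus that carries a translation flow of frequency $\om$, a Hamiltonian can be written, up to a constant, as
\begin{equation}\label{torus}\tag{$*$}
H(\theta,r)=\om\cdot r+O(r^2),\qquad (\theta,r)\in\T^d\times\R^d,
\end{equation}
with equations of motion $\dot\theta=\pa_rH$, $\dot r=-\pa_\theta H$. The corresponding form near an elliptic equilibrium is
\begin{equation}\label{point}\tag{$**$}
H(x,y)=\sum_{j=1}^d\frac{\om_j}{2}(x_j^2+y_j^2)+O\big(|(x,y)|^3\big),\qquad (x,y)\in\R^{2d}.
\end{equation}

Classical KAM theory gives KAM stability when the frequency of the nearby motions varies enough with the actions. Herman conjectured that for real analytic systems with a Diophantine $\om$, a positive measure of KAM tori exists in every neighborhood without any such assumption. His lecture \cite{He} states this for fixed points of symplectic maps. The versions for \eqref{torus} and \eqref{point} are stated in \cite{FK}, together with the stronger question of KAM stability.

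The conjecture holds for $d=2$ by the work of R\"ussmann \cite{Ru}. Eliasson, Fayad and Krikorian \cite{EFK,EFKp} proved KAM stability, for any $d$, when the gradient of the Birkhoff normal form does not take its values in a linear hyperplane. They also proved that in the opposite, degenerate, case a KAM torus lies in a subvariety of dimension at least $d+1$ foliated by KAM tori. In the $C^\infty$ category there are counterexamples for $d\geq4$ \cite{EFK}, and even for $d=3$ \cite{FS}.

In the analytic category, Fayad \cite{Fa} constructed the first Lyapunov unstable non-resonant elliptic equilibria, with Diophantine frequencies allowed when $d\geq4$. Farr\'e and Fayad \cite{FF} constructed Lyapunov unstable quasi-periodic tori. Fayad, Paradela, Saprykina and Seara \cite{FPSS} recently obtained both phenomena, for $d\geq5$, by perturbing non-degenerate integrable systems. These theorems produce escaping orbits, but they are compatible with KAM stability.

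A proof of the conjecture for equilibria was announced in the preprints \cite{Ga,GvS}, and \cite{Ga} indicates that tori can be treated similarly. The conjecture is nevertheless recorded as open in \cite{FK,Fa}. We do not use these preprints, and Theorem B below shows that the statement for tori is false in general.

\section{KAM stability in three degrees of freedom and its failure in four. General statements}

\subsection{KAM stability without non-degeneracy}

We begin with the positive result.

\begin{theoA}
Let $d=3$ and let $H$ be a real analytic Hamiltonian of the form \eqref{torus} or \eqref{point}, with $\om$ Diophantine. Then the torus $\T^3\times\{0\}$, respectively the origin, is KAM stable.
\end{theoA}

The tori that fill most of the $\rho$-neighborhood are contained in an $O(\rho)$-neighborhood. Analyticity cannot be replaced by $C^\infty$ smoothness, by \cite{FS}. Theorem A follows from a result on arbitrary analytic perturbations of three Diophantine rotators, stated as Theorem \ref{theo.family} in Section \ref{sec.three}.

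\subsection{Tori from whose neighborhood almost every orbit escapes}

With one more degree of freedom, even the positive measure statement fails.

\begin{theoB}
Let $d\geq4$ and let $\om\in\R^d$ have rationally independent coordinates. There exist a compact neighborhood $\mathcal U$ of $\T^d\times\{0\}$ and a real analytic Hamiltonian $H$ on $\mathcal U$, of the form \eqref{torus}, such that
\begin{itemize}
\item Lebesgue almost every point of $\mathcal U$ leaves $\mathcal U$, both in the future and in the past;
\item every KAM torus contained in $\mathcal U$ lies in the hypersurface $\{H=0\}$.
\end{itemize}
\end{theoB}

In particular, $\mathcal U$ contains no invariant set of positive measure. Together with the known case $d\leq2$, the two theorems give the following.

\begin{coro}
For $d\leq3$, every KAM torus of a real analytic Hamiltonian in $d$ degrees of freedom is KAM stable. For $d\geq4$, every Diophantine $\om\in\R^d$ is the frequency of a KAM torus of a real analytic Hamiltonian that is not accumulated by a positive measure of invariant tori.
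\end{coro}

The construction of Theorem B is specific to tori. Equilibria with $d\geq4$ are not treated in this paper.

\subsection{About the mechanisms that will be used}

Along a ray in action space, KAM theory attaches to $H$ a smooth curve of frequencies whose Taylor series is given by the Birkhoff normal form. In the degenerate case this series lies in a hyperplane that contains $\om$, and most vectors of this hyperplane are Diophantine. The difficulty is that the actual curve may leave the hyperplane by a flat amount, and thereby become resonant. Both theorems come from a study of this flat deviation.

For $d=3$, the projectivized hyperplane is a straight line. On the complexification of a real line all the resonances are real, so the deviation is very close to a holomorphic function on a half-disc. We deduce that it either vanishes or has enough curvature to restore transversality. Uniqueness properties of this kind in small divisor problems were studied by Marmi and Sauzin \cite{MS}, by Carminati, Marmi and Sauzin \cite{CMS}, and by Trujillo \cite{Tr}. Harmonic measure estimates along a KAM scheme are central in Krikorian's work \cite{Kr}.

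For $d=4$, the projectivized hyperplane is a plane, in which the formal curve can be a parabola. Resonances are then dense among the complex values of the parameter. Each of them can be used to place a pole in the fourth frequency. Series of such poles need not be quasi-analytic, a phenomenon that goes back to Wolff and Denjoy \cite{Wo,De}. This lets us lock the fourth frequency on a resonance over whole intervals of the parameter.

Locking frequencies on successive intervals is the strategy of the smooth counterexamples of \cite{EFK,FS}. A conserved quantity that sweeps the frequency through resonances is also the main device of \cite{Fa}; here this quantity is the energy. In four degrees of freedom we have no spare frequency to keep locked while the fourth one moves from one resonant value to the next. We hide each of these transitions in a thin zone where the first three frequencies are almost resonant, and where a potential expels the orbits.

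\medskip

Sections \ref{sec.counter} and \ref{sec.three} prove Theorem A. Sections \ref{sec.flows} and \ref{sec.B} prove Theorem B and can be read independently. We use the $\ell^1$ norm for integer vectors and the maximum norm for other vectors. A holomorphic function is called real if it is real for real arguments. The letters $C$ and $c$ denote positive constants that may change from line to line.

\section{Counter terms and small divisors}\label{sec.counter}

In this section and the next, $d=3$ and $\om\in\DC(\kappa_0,\tau)$ is fixed.

\subsection{A counter term theorem}

We need a version of the counter term theorem of Moser \cite{Mo} and Herman, close to the one in \cite{EFK}. We treat the inverses of the small divisors as independent variables, which makes the dependence on complex frequencies easy to follow.

Let $\mathcal A_\sigma$ be the space of bounded holomorphic functions on
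$$D_\sigma=\{(\theta,r)\in(\C/2\pi\Z)^3\times\C^3:|\Im\theta|<\sigma,\ |r|<\sigma\},$$
with the supremum norm $\|\cdot\|_\sigma$. Let $\mathcal M$ be the Banach space of complex sequences $\mu=(\mu_\nu)_{\nu\in\Z^3\setminus\{0\}}$ with $\|\mu\|=\sup|\mu_\nu|e^{-\sqrt{|\nu|}}<\infty$.

\begin{prop}\label{prop.counter}
Given $\sigma,M>0$, there exist $\eta,C>0$ and holomorphic maps
$$(f,\mu)\mapsto\Lambda(f,\mu)\in\C^3,\qquad (f,\mu)\mapsto\Phi(f,\mu)-\id\in\mathcal A_{\sigma/2}^6,$$
defined for $\|f\|_\sigma<\eta$, $\|\mu\|<M$, and bounded by $C\|f\|_\sigma$, with the following properties. The map $\Phi$ is symplectic. If $f$ is real and $\mu$ is real and odd in $\nu$, then $\Lambda$ and $\Phi$ are real. If moreover $\mu_\nu=1/(\nu\cdot\varpi)$ for some $\varpi\in\R^3$ and all $\nu$, then
\begin{equation}\label{eq.conj}
\big((\varpi+\Lambda)\cdot r+f\big)\circ\Phi=\mathrm{const}+\varpi\cdot r+O(r^2).
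\end{equation}
\end{prop}

\begin{proof}
Write $\{F,G\}=\pa_\theta F\cdot\pa_rG-\pa_rF\cdot\pa_\theta G$, and let $\Phi^t_\chi$ be the flow of a Hamiltonian $\chi$. Let $\Pi$ take the Taylor polynomial of degree one in $r$. For $u=\sum u_\nu(r)e^{i\nu\cdot\theta}$ affine in $r$, put
$$[u]=\pa_ru_0\in\C^3,\qquad \mathsf Du=-i\sum_{\nu\neq0}\mu_\nu u_\nu(r)e^{i\nu\cdot\theta}.$$
Since $\sqrt{|\nu|}\leq\frac1{2\delta}+\frac{\delta}{2}|\nu|$, we have $\|\mathsf Du\|_{\sigma'-\delta}\leq Ce^{1/\delta}\|u\|_{\sigma'}$.

Let $\sigma_0=\sigma$ and $\sigma_{j+1}=\sigma_j-\frac{\sigma}{4(j+1)^2}$, so that $\sigma_j>\sigma/2$. Starting from $(f_0,\Lambda_0,\Phi_0)=(f,0,\id)$, we construct $f_j\in\mathcal A_{\sigma_j}$, $\Lambda_j\in\C^3$ and symplectic maps $\Phi_j:D_{\sigma_j}\to D_\sigma$. The induction hypothesis is that $\|f_j\|_{\sigma_j}$ and $\|\Phi_j-\id\|_{\sigma_j}$ are less than a fixed small constant, and that $P_j=r\circ\Phi_j$ is affine in $r$.

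Put $g=\Pi f_j$, $R=f_j-g$, $e_j=\|g\|_{\sigma_j}$, and define $\mathsf Nu=\Pi\{R,\mathsf Du\}$ for $u$ affine in $r$. Since $R=O(r^2)$, the function $\mathsf Nu$ vanishes on $\{r=0\}$, and $\mathsf Nu=0$ whenever $u$ vanishes there. Hence $\mathsf N^2=0$. We choose $\lambda\in\C^3$ such that
$$u=(1+\mathsf N)(g+\lambda\cdot P_j)\quad\text{satisfies}\quad[u]=0.$$
This is possible, uniquely and with $|\lambda|\leq Ce_j$. Indeed $\mathsf N(\lambda\cdot r)=0$, so the linear map $\lambda\mapsto[(1+\mathsf N)(\lambda\cdot P_j)]$ is within $C\|P_j-r\|_{\sigma/2}$ of the identity. With $\chi=\mathsf Du$, set
$$\Lambda_{j+1}=\Lambda_j+\lambda,\qquad\Phi_{j+1}=\Phi_j\circ\Phi^1_\chi,\qquad
f_{j+1}=(f_j+\lambda\cdot P_j)\circ\Phi^1_\chi-\int_0^1u\circ\Phi^t_\chi\,dt.$$
As $\chi$ is affine in $r$, so is $P_{j+1}$. By Taylor's formula,
\begin{multline*}
f_{j+1}=R+\{R,\chi\}+g+\lambda\cdot P_j-u\\
+\int_0^1\big\{g+\lambda\cdot P_j+(1-t)(\{R,\chi\}-u),\chi\big\}\circ\Phi^t_\chi\,dt .
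\end{multline*}
The terms before the integral are annihilated by $\Pi$, because $(1-\mathsf N)u=g+\lambda\cdot P_j$. Let $\Gamma_j=e^{C(j+1)^2}$ with $C$ large. Cauchy's estimates show that if $\Gamma_je_j\leq1$, then the step is well defined on $D_{\sigma_{j+1}}$, it changes $f_j$, $\Lambda_j$ and $\Phi_j$ by at most $\Gamma_je_j$, and $e_{j+1}\leq\Gamma_je_j^2$.

Since $\sum2^{-j}\ln\Gamma_j<\infty$, we get $e_j\leq(Ce_0)^{2^j}$. For small $\eta$ this gives $\sum\Gamma_je_j\leq C\|f\|_\sigma$, which closes the induction. The three sequences converge on $D_{\sigma/2}$, uniformly in $(f,\mu)$. Each step is holomorphic in $(f,\mu)$ and preserves reality, so the same holds for the limits $f_\infty$, $\Lambda$, $\Phi$.

Suppose finally that $\mu_\nu=1/(\nu\cdot\varpi)$. Then $\{\varpi\cdot r,\chi\}=\mathrm{const}-u$, because $[u]=0$. By induction,
$$\big((\varpi+\Lambda_j)\cdot r+f\big)\circ\Phi_j=\mathrm{const}+\varpi\cdot r+f_j .$$
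Since $\Pi f_\infty=0$, this gives \eqref{eq.conj}.
\end{proof}

\subsection{Cutting off the small divisors}\label{sec.cut}

Let $\Delta_\nu=C_0e^{|\nu|^{1/4}}$, with $C_0$ so large that $\Delta_\nu|\nu\cdot\om|\geq2$ for all $\nu\neq0$. We say that $\varpi\in\C^3$ is {\it $\nu$-admissible} if $\Delta_\nu|\nu\cdot\varpi|\geq1$, and {\it admissible} if this holds for all $\nu\neq0$. Treating small and large $|\nu|$ separately gives the following fact.

\begin{itemize}
\item[($\mathcal D$)] Given $\kappa',\tau'>0$, there is a neighborhood of $\om$ in $\C^3$ in which, for every $\nu\neq0$, the inequality $|\nu\cdot\varpi|\geq\kappa'|\nu|^{-\tau'}$ implies that $\varpi$ is $\nu$-admissible.
\end{itemize}

Let $\psi(z)=\psi_0(|z|)/z$, where $\psi_0$ is real and smooth, vanishes near $0$, and equals $1$ on $[\frac12,\infty)$. For $\varpi\in\C^3$ define
$$\mu_\nu(\varpi)=\Delta_\nu\,\psi(\Delta_\nu\,\nu\cdot\varpi).$$
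Near a $\nu$-admissible vector, this is the holomorphic function $1/(\nu\cdot\varpi)$. Its real derivatives of order $j\geq0$ satisfy
\begin{equation}\label{eq.mu}
|\pa^j\mu_\nu|\leq C_j\Delta_\nu^{j+1}|\nu|^j\leq C_j'e^{\sqrt{|\nu|}/2}.
\end{equation}
Thus $\mu:\C^3\to\mathcal M$ is $C^\infty$ in the real sense, and is bounded together with each of its derivatives. For real $\varpi$, the sequence $\mu(\varpi)$ is real and odd.

\subsection{Diophantine points on curves}

We recall a standard sublevel estimate (see \cite{Py}). If $g$ is a real $C^j$ function on an interval, $j\geq1$, and $|g^{(j)}|\geq\eta$ everywhere, then
\begin{equation}\label{eq.sub}
\Leb\{|g|\leq\delta\}\leq C_j(\delta/\eta)^{1/j}.
\end{equation}

\begin{lemm}\label{lem.curve}
Let $\Gamma$ be a $C^\infty$ curve in $\R^3$ with $\Gamma(0)=\om$. Suppose that $\Gamma$ is contained in the span $\cV$ of the vectors $\Gamma^{(j)}(0)$, $j\geq0$. Then there is $\tau'\geq\tau$ such that $\{t:\Gamma(t)\in\DC(\kappa_0/2,\tau')\}$ has density one at $0$.
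\end{lemm}

\begin{proof}
Take $n\geq1$ such that the derivatives of order at most $n$ span $\cV$. There is an interval around $0$ with the following property: for each linear form $l$ of norm one on $\cV$, some derivative of $l\circ\Gamma$ of order at most $n$ has modulus at least $c$ on the whole interval. Since $\om\in\cV$, the restriction of $\nu$ to $\cV$ has norm at least $c|\nu|^{-\tau}$.

Let $\tau'=\tau+n(\tau+5)$. By \eqref{eq.sub}, the set where $|\nu\cdot\Gamma|<\frac{\kappa_0}{2}|\nu|^{-\tau'}$ has measure at most $C|\nu|^{-\tau-5}$. It meets $[-\rho,\rho]$ only if $|\nu|^{-\tau-1}\leq C\rho$. The total measure of these sets in $[-\rho,\rho]$ is thus at most $C\rho\sum|\nu|^{-4}$, the sum being over $|\nu|\geq c\rho^{-1/(\tau+1)}$. This is $o(\rho)$.
\end{proof}

\section{Perturbations of three rotators. Proof of Theorem A}\label{sec.three}

Let $O\subset\R^3$ be open, let $f$ be real analytic near $\{0\}\times\T^3\times O$, and consider
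$$H_\eps(\theta,r)=\om\cdot r+\eps f(\eps,\theta,r).$$

\begin{theo}\label{theo.family}
Let $Q\subset O$ be compact and let $\eta>0$. For all $\eps>0$ outside a set of density zero at $0$, the set $\T^3\times Q$ is covered, up to measure $\eta$, by KAM tori of $H_\eps$. These tori are $O(\eps)$-close to tori $\{r=\mathrm{const}\}$.
\end{theo}

\begin{proof}[Proof of Theorem A]
For every small $\rho$, the conclusion of Theorem \ref{theo.family} holds for some $\eps\in[\rho/2,\rho]$.

In case \eqref{torus}, take $H_\eps(\theta,r)=\eps^{-1}H(\theta,\eps r)$ and $Q=[-2,2]^3$. The KAM tori of $H$ then cover $\{|r|\leq\rho\}$ up to measure $\eta\rho^3$.

In case \eqref{point}, let $z(\theta,r)=(\sqrt{2r_j}\cos\theta_j,-\sqrt{2r_j}\sin\theta_j)_{j\leq3}$. Take $H_\eps=\eps^{-2}H(\eps z(\theta,r))$, $O=(0,\infty)^3$ and $Q=[\eta,4]^3$. The KAM tori of $H$ then cover the $\rho$-neighborhood of the origin up to measure $C\eta\rho^6$.

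Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\subsection{The frequency map}

Let $Q'\subset O$ be a compact neighborhood of $Q$. Put $f_{\eps,I}(\theta,r)=\eps f(\eps,\theta,I+r)$. For a small $\sigma$, this is an element of $\mathcal A_\sigma$ of size $O(\eps)$ that depends holomorphically on $\eps\in\C$ near $0$ and on $I$ near $Q'$. Consider the equation
\begin{equation}\label{eq.Omega}
\varpi=\om-\Lambda\big(f_{\eps,I},\mu(\varpi)\big),\qquad\varpi\in\C^3 .
\end{equation}
For small $\eps$ its right-hand side is a contraction. The unique solution $\Omega(\eps,I)$ is $C^\infty$, is real for real arguments, and satisfies $\Omega(0,I)=\om$.

Call a real pair $(\eps,I)$ {\it good} if $\Omega(\eps,I)$ is admissible and Diophantine. For a good pair, \eqref{eq.conj} shows that
\begin{equation}\label{eq.param}
\theta\mapsto(0,I)+\Phi\big(f_{\eps,I},\mu(\Omega(\eps,I))\big)(\theta,0)
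\end{equation}
parametrizes a KAM torus of $H_\eps$.

\begin{prop}\label{prop.ray}
For every $I\in Q'$, the set of $\eps>0$ such that $(\eps,I)$ is not good has density zero at $0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{theo.family}]
Let $m(\eps)$ be the measure of the set of $I\in Q'$ such that $(\eps,I)$ is not good. By Proposition \ref{prop.ray}, Fubini's theorem and dominated convergence, $\rho^{-1}\int_0^\rho m(\eps)\,d\eps\to0$. So $\{m>\eta/C\}$ has density zero at $0$, for any constant $C$.

As a function of $(\theta,I)$, the map \eqref{eq.param} is $O(\eps)$-close to the identity in the $C^1$ norm. Hence it maps $\T^3\times Q'$ onto a set containing $\T^3\times Q$, and the pairs that are not good account for a measure at most $Cm(\eps)$.
\end{proof}

The rest of this section proves Proposition \ref{prop.ray}. We fix $I$ and drop it from the notation.

\subsection{Truncated frequency maps}

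Each $\mu_\nu$ is holomorphic near $\om$, so all derivatives of $\mu$ at $\om$ are $\C$-multilinear. By \eqref{eq.Omega}, the Taylor series of $\Omega$ at $0\in\C$ is therefore a power series in $\eps$ alone, with no $\bar\eps$. Its coefficients are real. Let $\cV\subset\R^3$ be their span; it contains $\om$.

If $\dim\cV=3$, Proposition \ref{prop.ray} follows from Lemma \ref{lem.curve} and ($\mathcal D$).

Otherwise, let $\pi$ be a linear projection of $\R^3$ onto $\cV$, extended to $\C^3$. The function $\Omega-\pi\Omega$ is flat at $0$. For $K\in[0,\infty]$ define
$$\mu^K_\nu(\varpi)=\begin{cases}\mu_\nu(\varpi)&\text{if }|\nu|\leq K,\\ \mu_\nu(\pi\varpi)&\text{if }|\nu|>K,\end{cases}$$
and let $\Omega^K(\eps)$ be the solution of \eqref{eq.Omega} with $\mu^K$ in place of $\mu$. Thus $\Omega^\infty=\Omega$. By \eqref{eq.mu} and the implicit function theorem, the maps $\Omega^K$ are defined on a common disc, are bounded in each $C^j$ norm uniformly in $K$, and satisfy
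\begin{equation}\label{eq.close}
\|\Omega^K-\Omega\|_{C^j}\leq C_je^{-\sqrt K/2}.
\end{equation}
Since $\Omega(\eps)$ solves the equation for $\Omega^K(\eps)$ up to an error $O(|\Omega-\pi\Omega|)$, we also have
\begin{equation}\label{eq.flat}
|\Omega^K(\eps)-\Omega(\eps)|\leq C|\Omega(\eps)-\pi\Omega(\eps)|.
\end{equation}
In particular, all the $\Omega^K$ have the same Taylor series at $0$. We will use two more properties. The first is obtained by differentiating the equation, and the second from the uniqueness of its solution.

\begin{itemize}
\item[($\mathcal H$)] If $\Omega^K(\eps)$ is $\nu$-admissible for $0<|\nu|\leq K$, and $\pi\Omega^K(\eps)$ is admissible, then the differential of $\Omega^K$ at $\eps$ is $\C$-linear.
\item[($\mathcal E$)] If $\Omega^0(\eps)=\pi\Omega^0(\eps)$, then $\Omega(\eps)=\Omega^0(\eps)$.
\end{itemize}

Suppose that $\dim\cV=1$. Then $\pi\Omega^0(\eps)$ is a multiple of $\om$ close to $\om$, hence admissible. By ($\mathcal H$), $\Omega^0$ is holomorphic near $0$. The flat function $\Omega^0-\pi\Omega^0$ thus vanishes. By ($\mathcal E$), $\Omega(\eps)$ is a multiple of $\om$, and every small real $\eps$ is good.

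\subsection{The case where $\cV$ is a plane}

\subsubsection*{Step 1. The deviation as a function on a half-disc}

Let $(\om,v)$ be a basis of $\cV$, and let $\gamma$ span $\ker\pi$. Write
$$\Omega^K(\eps)=\lambda_K(\eps)\big(\om+s_K(\eps)\,v+\tilde\varphi_K(\eps)\,\gamma\big),\qquad\lambda_K(0)=1 .$$
The functions $\tilde\varphi_K$ are flat at $0$. The common Taylor series of the $s_K$ is not zero, because $\dim\cV=2$. After rescaling $v$, it starts with $\eps^m$ for some $m\geq1$.

Since this series does not involve $\bar\eps$, the quotient $s_K/\eps^m$ is smooth, and its $C^j$ norm is controlled by the $C^{j+m+1}$ norm of $s_K$. So $t_K=\eps\,(s_K/\eps^m)^{1/m}$ is a smooth local diffeomorphism of $(\C,0)$, uniformly in $K$. It is real on $\R$, and $t_K^m=s_K$. On a small closed half-disc $\{|s|\leq\rho_0,\ \Im s\geq0\}$ we define, with the principal root,
$$\varphi_K(s)=\tilde\varphi_K\big(t_K^{-1}(s^{1/m})\big),\qquad\varphi=\varphi_\infty .$$
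Positive values of $s$ correspond to positive values of $\eps$, and this correspondence preserves sets of density zero at $0$.

The functions $\varphi_K$ are smooth and flat at $0$, uniformly in $K$. By \eqref{eq.close},
\begin{equation}\label{eq.phiK}
|\pa^2(\varphi_K-\varphi)(s)|\leq C|s|^{-2}e^{-\sqrt K/2}.
\end{equation}
By \eqref{eq.flat}, both $\tilde\varphi_0(\eps)$ and $s_0(\eps)-s_\infty(\eps)$ are $O(|\tilde\varphi_\infty(\eps)|)$. As $\varphi_0$ is Lipschitz, this gives
\begin{equation}\label{eq.phi0}
|\varphi_0(iy)|\leq C|\varphi(iy)|\qquad\text{for small }y>0.
\end{equation}

\subsubsection*{Step 2. Holomorphy}

By Lemma \ref{lem.curve}, there is $\tau'$ such that the closed set
$$E=\{x\in\R:\om+xv\in\DC(\kappa_0/2,\tau')\}$$
contains $0$ and has density one at $0$. Put
$$Z_\rho=\{s\in\C:|s|<\rho,\ \Im s>\dist(\Re s,E)\}.$$
If $A,B,x$ are real and $\Im s>|\Re s-x|$, then $|A+Bs|\geq|A+Bx|/\sqrt2$. Hence
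\begin{equation}\label{eq.cone}
|\nu\cdot(\om+sv)|\geq\tfrac{\kappa_0}{3}|\nu|^{-\tau'}\qquad\text{for }s\in Z_\rho\cup E,\ \nu\neq0 .
\end{equation}
By ($\mathcal D$) and ($\mathcal H$), $\varphi_0$ is holomorphic on $Z_{\rho_0}$, if $\rho_0$ is small enough.

The set $Z_{8\rho}$ contains the sector $S_{8\rho}=\{|s|<8\rho,\ \Im s>|\Re s|\}$. Let $J_\rho$ be the segment $[i\rho/2,i\rho]$. By the two constants theorem and scale invariance, there is a universal $\beta>0$ such that
\begin{equation}\label{eq.two}
\max_{J_\rho}|g|\leq\big(\max_{J_{\rho/2}}|g|\big)^\beta
\end{equation}
for every holomorphic $g$ with $|g|\leq1$ on $S_{8\rho}$. Fix $p>2$ with $2^p\beta\geq2$.

From now on $\rho$ is a small negative power of $2$, and
$$K=\rho^{-16p}.$$
By uniform flatness, $K^{\tau'+1}\sup_{|s|\leq8\rho}|\varphi_K|\to0$ as $\rho\to0$. So for $|\nu|\leq K$ and $s\in Z_{8\rho}$, inequality \eqref{eq.cone} remains true, with $\kappa_0/4$, when $\varphi_K(s)\gamma$ is added to $\om+sv$. By ($\mathcal D$) and ($\mathcal H$), $\varphi_K$ is holomorphic on $Z_{8\rho}$.

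The function $g_\rho=\varphi_K''$ is thus holomorphic on $Z_{8\rho}$, continuous on its closure, and bounded by $1$. By \eqref{eq.phiK},
\begin{equation}\label{eq.err}
|\pa^2(\varphi_K-\varphi)(s)|\leq e^{-\rho^{-4p}}\qquad\text{for }\rho/4\leq|s|\leq\rho .
\end{equation}

\subsubsection*{Step 3. A dichotomy}

Let
$$M(\rho)=\max_{\rho/2\leq y\leq\rho}\Big|\frac{d^2}{dy^2}\varphi(iy)\Big| .$$
If $M(\rho/2)\leq e^{-(\rho/2)^{-p}}$ and $\rho$ is small, then \eqref{eq.two} for $g_\rho$ and \eqref{eq.err} give
$$M(\rho)\leq e^{-\rho^{-4p}}+\big(e^{-2^p\rho^{-p}}+e^{-\rho^{-4p}}\big)^\beta\leq e^{-\rho^{-p}} .$$
Consequently the inequality $M(\rho)\leq e^{-\rho^{-p}}$ either holds for all small $\rho$, or fails for all small $\rho$.

Suppose that it holds. Integrating twice from $0$ and using \eqref{eq.phi0}, we get $|\varphi_0(iy)|\leq Ce^{-(2y)^{-p}}$. Now $\varphi_0$ is bounded and holomorphic in a sector of opening $\pi/2$, and $p>2$. By the Phragm\'en--Lindel\"of principle, $\varphi_0$ vanishes on this sector. Every small $x\in E$ is joined to the sector by a vertical segment whose interior lies in $Z_{\rho_0}$, so $\varphi_0(x)=0$.

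For a small $x>0$ in $E$ and $\eps=t_0^{-1}(x^{1/m})$, property ($\mathcal E$) now gives $\Omega(\eps)=\lambda_0(\eps)(\om+xv)$. These values of $\eps$ are good by ($\mathcal D$). As $E$ has density one at $0$, Proposition \ref{prop.ray} holds in this case.

We may therefore assume that $M(\rho)>e^{-\rho^{-p}}$ for all small $\rho$.

\subsubsection*{Step 4. Curvature on the real axis}

By \eqref{eq.err}, there is $s_*\in J_\rho$ with $|g_\rho(s_*)|\geq e^{-2\rho^{-p}}$. Consider the compact set
$$E'=\{x\in E\cap[\rho/2,\rho]:|g_\rho(x)|\leq e^{-\rho^{-2p}}\}.$$
Let $u_1$ be the harmonic measure of $E'$ in the upper half-disc of radius $8\rho$. Let $u_2$ be the harmonic measure of $[-16\rho,16\rho]\setminus E$ in the upper half-plane. We claim that
$$\ln|g_\rho|+\rho^{-2p}(u_1-2u_2)\leq0\qquad\text{on }Z_{8\rho}.$$
The left-hand side is subharmonic, so it is enough to check this at the boundary.
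\begin{itemize}
\item At a point of $E'$ it holds because $u_1\leq1$.
\item At any other real boundary point, and on the circle $|s|=8\rho$, the function $u_1$ tends to $0$.
\item At the remaining boundary points, $\Im s=\dist(\Re s,E)>0$. The open interval of center $\Re s$ and radius $\Im s$ then misses $E$, so $u_2(s)\geq\frac12$.
\end{itemize}
Evaluating at $s_*$ gives $u_1(s_*)\leq2u_2(s_*)+2\rho^p$. We have $u_2(s_*)\to0$ as $\rho\to0$, because $E$ has density one at $0$. Since $u_1(s_*)\geq c\Leb(E')/\rho$, it follows that $\Leb(E')=o(\rho)$.

The set $E_\rho=(E\cap[\rho/2,\rho])\setminus E'$ thus fills $[\rho/2,\rho]$ up to measure $o(\rho)$. By \eqref{eq.err},
\begin{equation}\label{eq.curv}
|\varphi''(x)|\geq\tfrac12e^{-\rho^{-2p}}\qquad\text{for }x\in E_\rho .
\end{equation}

\subsubsection*{Step 5. Exclusion of the resonances}

For $x\in[\rho/2,\rho]$, let $q_\nu(x)=\nu\cdot(\om+xv+\varphi(x)\gamma)$. If $|\nu|\leq K$, then \eqref{eq.cone} and the flatness of $\varphi$ give $|q_\nu|\geq\frac{\kappa_0}{4}|\nu|^{-\tau'}$ on $E_\rho$.

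Let $|\nu|>K$. We have
$$\nu\cdot\om=q_\nu-xq_\nu'+\frac{x\varphi'-\varphi}{\varphi''}\,q_\nu''\qquad\text{on }E_\rho.$$
By \eqref{eq.curv}, at each point of $E_\rho$ one of $|q_\nu|$, $|q'_\nu|$, $|q_\nu''|$ is therefore at least
$$\eta_\nu=c|\nu|^{-\tau}e^{-\rho^{-2p}}.$$
Since $\|q_\nu\|_{C^3}\leq C|\nu|$, we can cover $E_\rho$ by at most $C|\nu|/\eta_\nu$ intervals, on each of which one of these three functions stays above $\eta_\nu/2$. With $\delta_\nu=\eta_\nu^3|\nu|^{-12}$, estimate \eqref{eq.sub} gives
$$\Leb\{x\in E_\rho:|q_\nu(x)|\leq\delta_\nu\}\leq C\frac{|\nu|}{\eta_\nu}\Big(\frac{\delta_\nu}{\eta_\nu}\Big)^{1/2}=C|\nu|^{-5}.$$
The sum over $|\nu|>K$ is $O(K^{-2})=o(\rho)$. At the remaining points of $E_\rho$, for all $|\nu|>K$,
$$|q_\nu|\geq c\,e^{-3\rho^{-2p}}|\nu|^{-3\tau-12}\geq c\,e^{-3|\nu|^{1/8}}|\nu|^{-3\tau-12}.$$
Together with the bound for $|\nu|\leq K$, the first inequality shows that the corresponding vector $\Omega(\eps)$ is Diophantine. The second inequality and ($\mathcal D$) show that it is admissible when $\rho$ is small.

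So the values of $s$ that are not good occupy a measure $o(\rho)$ in each dyadic interval $[\rho/2,\rho]$. This finishes the proof of Proposition \ref{prop.ray}, and with it that of Theorem A.\hfill$\Box$

\section{Analytic families of flows with a non quasi-analytic frequency}\label{sec.flows}

Fix $\om'=(\om_1,\om_2,\om_3)\in\R^3$ with $\om_1\neq0$, and consider the parabola
$$w(h)=(\om_1,\ \om_2+h,\ \om_3+h^2).$$
Let $\T^k_\sigma=\{\theta\in(\C/2\pi\Z)^k:|\Im\theta|<\sigma\}$. We call a family $u_h(\theta)$ of real holomorphic functions on $\T^k_1$
\begin{itemize}
\item {\it analytic} if it is bounded and holomorphic on $\{h\in\C:|h|<1\}\times\T^k_1$;
\item {\it Lipschitz} if it is defined for $h\in(-1,1)$, and is bounded and Lipschitz in $h$ for the supremum norm on $\T^k_1$.
\end{itemize}
Let $\mathcal G$ be the space of real compactly supported smooth functions $b$ on $\R$ whose Fourier transform satisfies $|\hat b(\xi)|\leq C_be^{-|\xi|^{19/20}}$. It contains the compactly supported Gevrey functions of order less than $20/19$. In particular, it contains functions equal to $1$ on a given compact interval and supported in a given neighborhood of it.

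\begin{theo}\label{theo.flows}
There exist an analytic family of vector fields $Y_h$ on $\T^3$ and a family of diffeomorphisms $\Phi_h$ of $\T^3$ with the following properties.
\begin{itemize}
\item[(i)] The family $\Phi_h-\id$ is Lipschitz and bounded by $1/100$. For $h\in(-1,1)$, $\Phi_h$ sends the constant vector field $w(h)$ to $Y_h$.
\item[(ii)] For every $b\in\mathcal G$, there are an analytic family of functions $G_h$ and a Lipschitz family of functions $F_h$ such that
\begin{equation}\label{eq.cohom}
G_h(\theta)+Y_h(\theta)\cdot\pa_\theta F_h(\theta)=b(h),\qquad h\in(-1,1),\ \theta\in\T^3 .
\end{equation}
\end{itemize}
\end{theo}

Thus each member of the analytic family $\dot\theta=Y_h(\theta)$, $\dot\theta_4=\om_4+G_h(\theta)$ of flows on $\T^4$ is analytically conjugate to the translation flow of frequency $(w(h),\om_4+b(h))$, although $b$ can be a bump function.

\subsection{Description of the construction}

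Suppose that for some non-real $h_j$ there is a holomorphic function $T_j$ on the torus with $Y_{h_j}\cdot\pa_\theta T_j=1$. Then
\begin{equation}\label{eq.pole}
\frac{1}{h-h_j}=\frac{1-Y_h\cdot\pa_\theta T_j}{h-h_j}+Y_h\cdot\pa_\theta\Big(\frac{T_j}{h-h_j}\Big),
\end{equation}
and the first term on the right has no pole. So \eqref{eq.cohom} can be solved for the function $1/(h-h_j)$.

We first select a large set of complex resonances $h_j$ of $w$. We then show that every $b\in\mathcal G$ is, up to a holomorphic function, a very rapidly converging series of such poles. Finally we build $Y_h$ by gluing, near each $h_j$, a model that has a function $T_j$.

\subsection{The nodes}

Let $n$ range over the powers of $4$ that are at least $n_0$, where $n_0$ is a large power of $4$ that depends only on $\om'$. For $k=(k_1,k_2,n^{10})\in\Z^3$ we have
$$k\cdot w(h)=n^{10}h^2+k_2h+k\cdot\om'.$$
This polynomial has the roots $x\pm iy$ if $x=-k_2/(2n^{10})$ and $x^2+y^2=k\cdot\om'/n^{10}$.

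Let $\zeta$ be a point of the grid $n^{-8}(\Z+i\Z)$ with $|\Re\zeta|\leq3$ and $\frac1{3n}\leq\Im\zeta\leq\frac2{3n}$. Choose $k_2$ so that $|x-\Re\zeta|\leq n^{-10}$, and then $k_1$ so that $|y^2-(\Im\zeta)^2|\leq|\om_1|n^{-10}$. This gives a root within $Cn^{-9}$ of $\zeta$, with $|k|\leq Cn^{10}$. We keep one such root for each $\zeta$, labeled by $k$. We also keep its complex conjugate, labeled by $-k$.

These points are the {\it nodes} of generation $n$. There are at most $n^{16}$ of them. We enumerate the nodes of all generations as $h_j$, with labels $k^j$ and generations $n_j$, and put $r_j=n_j^{-9}$. The discs $\{|h-h_j|\leq4r_j\}$ are pairwise disjoint, and the $j$-th one lies in $\{\frac1{4n_j}<|\Im h|<\frac1{n_j}\}$.

\subsection{Series of poles at the nodes}

\begin{lemm}\label{lem.poles}
For every $b\in\mathcal G$ there are a bounded holomorphic function $b_*$ on the unit disc and complex numbers $a_j$, with $|a_j|\leq C_be^{-n_j^{12}}$, such that
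$$b(h)=b_*(h)+\sum_j\frac{a_j}{h-h_j},\qquad h\in(-1,1).$$
\end{lemm}

\begin{proof}
We first approximate a single pole. Let $|\Re\zeta|\leq2$ and $|\Im\zeta|=\frac1{2n}$. Let $z_1,\dots,z_N$ be the nodes within distance $n^{-2}$ of $\zeta$. They are of generation $n$, and $cn^{12}\leq N\leq Cn^{12}$. Lagrange interpolation gives
\begin{equation}\label{eq.lagrange}
\frac1{h-\zeta}=\sum_{t=1}^N\frac{\ell_t(\zeta)}{h-z_t}+\frac1{h-\zeta}\prod_{t=1}^N\frac{\zeta-z_t}{h-z_t},\qquad
\ell_t(\zeta)=\prod_{t'\neq t}\frac{\zeta-z_{t'}}{z_t-z_{t'}}.
\end{equation}
The $z_t$ are $\frac12n^{-8}$-separated, so the $q$-th nearest one to a given $z_t$ is at distance at least $cn^{-8}\sqrt q$ from it. Therefore
$$|\ell_t(\zeta)|\leq\frac{(Cn^6)^{N-1}}{\sqrt{(N-1)!}}\leq e^{Cn^{12}}.$$
For $|\Im h|\leq\frac1{8n}$, the remainder in \eqref{eq.lagrange} is at most $8n(8/n)^N\leq e^{-cn^{12}\ln n}$.

Now let $u$ be holomorphic near the strip $\Sigma_n=\{|\Im h|\leq\frac1{2n}\}$, with supremum $\|u\|$ on $\Sigma_n$. Apply Cauchy's formula on the rectangle $\Sigma_n\cap\{|\Re h|\leq2\}$, and use \eqref{eq.lagrange} on its horizontal sides. On $(-1,1)$ we obtain
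\begin{equation}\label{eq.step}
u=v+\sum_{n_j=n}\frac{a_j}{h-h_j}+\tilde u,\qquad|a_j|\leq e^{Cn^{12}}\|u\| .
\end{equation}
Here $v$ is the contribution of the vertical sides; it is holomorphic and bounded by $\|u\|$ on the unit disc. The function $\tilde u$ is the integral of the remainder; it is holomorphic near $\Sigma_{4n}$ and bounded on $\Sigma_{4n}$ by $e^{-cn^{12}\ln n}\|u\|$.

Let $b_n(h)=\frac1{2\pi}\int_{|\xi|\leq n^{15}}\hat b(\xi)e^{ih\xi}\,d\xi$. Then $b_n\to b$ on $\R$. On $\Sigma_{4n}$,
$$|b_{4n}-b_n|\leq C_bn^{15}\exp\big(-n^{57/4}+Cn^{14}\big)\leq C_b'e^{-n^{14}}.$$
Put $u_{n_0}=b_{n_0}$. Given $u_n$, decompose it as in \eqref{eq.step}, with terms $v_n$ and $\tilde u_n$, and put $u_{4n}=\tilde u_n+b_{4n}-b_n$. If $n_0$ is large, induction gives
$$\|u_n\|\leq C_b\exp\big(-n^{12}\sqrt{\ln n}\big),$$
and hence the bound on the $a_j$. On $(-1,1)$ we have
$$b_{4n}=\sum_{n'\leq n}v_{n'}+\sum_{n_j\leq n}\frac{a_j}{h-h_j}+u_{4n}.$$
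The lemma follows, with $b_*=\sum v_n$.
\end{proof}

\subsection{The local models}

Fix a node $h_j$. Write $k=k^j$, $n=n_j$ and $\eps_j=e^{-n^{11}}$, and let $e_3=(0,0,1)$. Our model near $h_j$ is the complex vector field
$$Y^j_h(\theta)=w(h)+\eps_je^{ik\cdot\theta}e_3 .$$
Since $k\cdot w(h_j)=0$, we have
\begin{equation}\label{eq.time}
Y^j_{h_j}\cdot\pa_\theta T^0_j=1,\qquad\text{where }\ T^0_j=\frac{i\,e^{-ik\cdot\theta}}{k_3\eps_j}.
\end{equation}

Away from $h_j$ the model is linearizable, with the unperturbed frequency. Indeed, on the annulus $1<|h-h_j|/r_j<4$ we have $|k\cdot w(h)|=n^{10}|h-h_j||h-\bar h_j|\geq\frac12$. For such $h$ and for $\theta\in\T^3_4$, define
$$g^j_h(\theta)=\theta+\frac{i}{k_3}\ln\Big(1-\frac{k_3\eps_je^{ik\cdot\theta}}{k\cdot w(h)}\Big)e_3 .$$
Then $|g^j_h-\id|\leq e^{-n^{11}/2}$, and differentiation gives $Dg^j_h\,w(h)=Y^j_h\circ g^j_h$. So $g^j_h$ sends $w(h)$ to $Y_h^j$. Complex conjugation exchanges the models of conjugate nodes.

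\subsection{Gluing the models}

The next statement is a nonlinear splitting lemma of Cartan type (compare \cite{Fo}). Compositions and inverses are taken in $\theta$, for fixed $h$. Let
$$\mathcal O=\{h\in\C:|h-h_j|>2r_j\text{ for all }j\}\supset\R.$$

\begin{lemm}\label{lem.glue}
If $n_0$ is large, there are holomorphic maps $\Phi_h$ for $h\in\mathcal O$, and $A^j_h$ for $|h-h_j|<3r_j$, defined on $\T^3_{5/2}$ and within $1/100$ of the identity, such that
$$\Phi_h=A^j_h\circ g^j_h\quad\text{on }\T^3_2,\qquad\text{for }2r_j<|h-h_j|<3r_j .$$
The maps $A^j_h$ are holomorphic in $h$. The map $\Phi_h$ is continuous in $h\in\mathcal O$, holomorphic in $h\in\mathcal O\setminus\R$, and real and Lipschitz for $h\in\R$.
\end{lemm}

\begin{proof}
Let $t_l=1-2^{-l}$. At step $l\geq0$ we have maps $\id+c_j^l$, with $c_j^l$ holomorphic on
$$\{1+t_l<|h-h_j|/r_j<4-t_l\}\times\T^3_{4-t_l}.$$
Let $\|c_j^l\|$ be the supremum norm on this set, and let $\eta_l=\sum_j\|c_j^l\|$. We start with $c^0_j=g^j-\id$, so that $\eta_0\to0$ as $n_0\to\infty$.

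Split the Laurent series of $c^l_j$ at $h_j$ as $c_j^++c_j^-$, where $c_j^-$ contains the negative powers. Both parts are bounded by $C2^l\|c_j^l\|$, the first for $|h-h_j|/r_j<4-t_{l+1}$ and the second for $|h-h_j|/r_j>1+t_{l+1}$. Put
$$\beta^l=\sum_{j'}c_{j'}^-,\qquad\alpha_j^l=\sum_{j'\neq j}c_{j'}^--c_j^+ .$$
These functions are bounded by $C2^l\eta_l$. The first is defined on $\mathcal O$, and the second is holomorphic on the $j$-th disc. On the $j$-th annulus $\alpha^l_j+c^l_j=\beta^l$, and therefore
\begin{equation}\label{eq.glue}
(\id+\alpha_j^l)\circ(\id+c_j^l)=(\id+c_j^{l+1})\circ(\id+\beta^l),
\end{equation}
where
$$c_j^{l+1}=\big(\alpha_j^l\circ(\id+c_j^l)-\alpha_j^l\big)\circ(\id+\beta^l)^{-1}.$$
As long as $4^l\eta_l$ is small, Cauchy's estimates show that $c_j^{l+1}$ is well defined on the domain of step $l+1$, and that $\|c_j^{l+1}\|\leq C4^l\eta_l\|c_j^l\|$. For small $\eta_0$ we get by induction $\|c_j^l\|\leq16^{-l}\|c_j^0\|$. So $\alpha^l_j$ and $\beta^l$ are bounded by $C8^{-l}\eta_0$.

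The limits
$$\Phi=\lim_{l\to\infty}(\id+\beta^l)\circ\dots\circ(\id+\beta^0),\qquad A^j=\lim_{l\to\infty}(\id+\alpha_j^l)\circ\dots\circ(\id+\alpha_j^0)$$
thus exist uniformly on $\T^3_{5/2}$, and are within $C\eta_0$ of the identity. By \eqref{eq.glue}, $\Phi=A^j\circ g^j$. Continuity and holomorphy in $h$ pass to uniform limits, and the construction commutes with complex conjugation.

Finally, the real axis is at distance at least $1/(4n_j)$ from the $j$-th disc. For real $h$, Cauchy's estimate gives $|\pa_h\beta^l|\leq C8^{-l}\sum_jn_j\|c_j^0\|\leq C8^{-l}$. The $\theta$-derivatives of the $\beta^l$ are summable as well, so $\Phi_h$ is Lipschitz in $h\in\R$.
\end{proof}

\subsection{Proof of Theorem \ref{theo.flows}}

On $\T^3_{3/2}$, define
$$Y_h=(\Phi_h)_*w(h)\quad\text{for }h\in\mathcal O,\qquad Y_h=(A^j_h)_*Y^j_h\quad\text{for }|h-h_j|<3r_j .$$
The two definitions agree on the overlaps, by Lemma \ref{lem.glue}. So $Y_h$ is holomorphic for $h\notin\R$, and it is real for $h\in\R$.

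Let $x\in\R$. We have $Y_h\to Y_x$ when $h\to x$ within $\mathcal O$. The maximum principle for $Y_h-Y_x$ on the discs $\{|h-h_j|\leq\frac52r_j\}$ extends this to all $h\to x$. Hence $Y_h$ is continuous in $h\in\C$, and by Morera's theorem it is entire in $h$. This proves (i).

Let $T_j=T_j^0\circ(A^j_{h_j})^{-1}$. By \eqref{eq.time}, $Y_{h_j}\cdot\pa_\theta T_j=1$. Moreover $|T_j|\leq e^{2n_j^{11}}$ on $\T^3_{3/2}$. The function $(1-Y_h\cdot\pa_\theta T_j)/(h-h_j)$ is entire in $h$. Since $|h_j|\leq4$, the maximum principle bounds it by $Ce^{2n_j^{11}}$ on $\{|h|\leq5\}\times\T^3_1$.

Given $b\in\mathcal G$, take $b_*$ and $a_j$ from Lemma \ref{lem.poles}, and set
$$G_h=b_*(h)+\sum_ja_j\frac{1-Y_h\cdot\pa_\theta T_j}{h-h_j},\qquad F_h=\sum_j\frac{a_jT_j}{h-h_j}.$$
Because $|a_j|\leq C_be^{-n_j^{12}}$, the first series converges uniformly for $|h|<1$. The second converges uniformly for real $h$, together with its $h$-derivative, since then $|h-h_j|\geq1/(4n_j)$. Equation \eqref{eq.cohom} follows from \eqref{eq.pole}.

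As $Y_h$ and $b$ are real, we may replace $G_h(\theta)$ by $\frac12\big(G_h(\theta)+\overline{G_{\bar h}(\bar\theta)}\big)$, and likewise for $F_h$. This proves (ii).\hfill$\Box$

\section{Proof of Theorem B}\label{sec.B}

Let $d\geq4$. Write $\theta=(\theta',\theta_4,\dots,\theta_d)$ with $\theta'\in\T^3$, and take $w$, $Y_h$, $\Phi_h$ from Section \ref{sec.flows} for $\om'=(\om_1,\om_2,\om_3)$.

\subsection{The form of the Hamiltonian}

Suppose we are given
\begin{itemize}
\item a function $b$ with $b(0)=0$, an analytic family $G_h$ and a Lipschitz family $F_h$, which satisfy \eqref{eq.cohom} and $|G_h|,|F_h|\leq1$;
\item an analytic family of functions $V_h$ on $\T^d$ with $|V_h|\leq2$.
\end{itemize}
They will be chosen below. Consider the vector fields and the diffeomorphisms of $\T^d$
\begin{align*}
X_h(\theta)&=\big(Y_h(\theta'),\ \om_4+G_h(\theta'),\ \om_5,\dots,\om_d\big),\\
\Psi_h(\vartheta)&=\big(\Phi_h(\vartheta'),\ \vartheta_4-F_h(\Phi_h(\vartheta')),\ \vartheta_5,\dots,\vartheta_d\big).
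\end{align*}
By Theorem \ref{theo.flows}(i) and \eqref{eq.cohom}, for real $h$ the map $\Psi_h$ sends the constant vector field
$$\varpi(h)=\big(w(h),\ \om_4+b(h),\ \om_5,\dots,\om_d\big)$$
to $X_h$. Put
$$\mathcal F_h(\theta,r)=r\cdot X_h(\theta)+h^2V_h(\theta),$$
and define $H(\theta,r)$ to be the small solution $h$ of the equation
\begin{equation}\label{eq.H}
h=\mathcal F_h(\theta,r).
\end{equation}
By the implicit function theorem, there is $r_0>0$, independent of our choices, such that $H$ is real analytic near $\mathcal U=\{|r|\leq r_0\}$, with $|H|\leq\frac12$ and $|\pa_h\mathcal F_h|\leq\frac12$ at $h=H$ on $\mathcal U$.

We have $H=r\cdot X_0(\theta)+O(r^2)$ and $\varpi(0)=\om$. So the cotangent lift of the analytic diffeomorphism $\Psi_0$ puts $H$ in the form \eqref{torus}. It is therefore enough to prove the two assertions of Theorem B for $H$ and $\mathcal U$.

On the level $\{H=h\}$ we have $dH=(1-\pa_h\mathcal F_h)^{-1}d\mathcal F_h$. Hence the orbits of $H$ on this level are orbits of $\mathcal F_h$, up to a time change bounded above and below. For this fixed $h$, the symplectic change of variables $\theta=\Psi_h(\vartheta)$, $p=D\Psi_h(\vartheta)^Tr$ transforms $\mathcal F_h$ into $\varpi(h)\cdot p+W_h(\vartheta)$, where $W_h=h^2V_h\circ\Psi_h$. The equations of motion become
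\begin{equation}\label{eq.motion}
\dot\vartheta=\varpi(h),\qquad\dot p=-\nabla W_h(\vartheta).
\end{equation}
On $\mathcal U$ we have $|p|\leq R_0$, for a constant $R_0$ that is also independent of our choices.

\subsection{Two criteria for escape}

We denote Fourier coefficients by $\widehat W_h(\nu)$.

\begin{lemm}\label{lem.escape}
Consider the solutions of \eqref{eq.motion} for $t\geq0$, or for $t\leq0$.
\begin{itemize}
\item[(a)] Suppose that $\nu\cdot\varpi(h)=0$ and $\widehat W_h(\nu)\neq0$ for some $\nu\neq0$. Then $p(t)$ is unbounded for all $\vartheta(0)$ outside a null subset of $\T^d$.
\item[(b)] Suppose that $\varpi(h)$ is non-resonant and $|\widehat W_h(\nu)|>R_0|\nu\cdot\varpi(h)|$ for some $\nu\neq0$. Then no solution stays in $\{|p|\leq R_0\}$.
\end{itemize}
\end{lemm}

\begin{proof}
(a) Let $\overline W$ be the sum of the harmonics of $W_h$ that are orthogonal to $\varpi(h)$. This is a non-constant real analytic function, so its critical set is null. The claim follows since $p(t)/t\to-\nabla\overline W(\vartheta(0))$.

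(b) By unique ergodicity, the time average of $\dot p(t)e^{-i\nu\cdot\vartheta(t)}$ equals $-i\nu\widehat W_h(\nu)$. If $|p(t)|\leq R_0$, integration by parts bounds this average by $R_0|\nu\cdot\varpi(h)|$, a contradiction.
\end{proof}

To apply these criteria we need non-vanishing Fourier coefficients. For an analytic family $V$, let $L_\nu V(h)$ be the Fourier coefficient of index $\nu$ of $V_h\circ\Psi_h$.

Let $\mathcal B_0$ be the Banach space of analytic families that depend only on $\theta'$. Let $\mathcal B_1$ be the Banach space of those with zero mean in $(\theta_4,\dots,\theta_d)$. Put
$$\mathcal N_0=(\Z^3\setminus\{0\})\times\{0\},\qquad\mathcal N_1=\Z^d\setminus(\Z^3\times\{0\}).$$
Note that $\Psi_h$ acts by translations on the last $d-3$ angles. So if $V=V^0+V^1$ with $V^\iota\in\mathcal B_\iota$, then $L_\nu V=L_\nu V^\iota$ for $\nu\in\mathcal N_\iota$, $\iota=0,1$. Moreover, for $\nu\in\mathcal N_0$ the function $L_\nu V^0$ depends only on $V^0$ and $\Phi_h$, and not on $F_h$.

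\begin{lemm}\label{lem.generic}
Fix $\Psi_h$ and $\iota\in\{0,1\}$. For $V$ in a residual subset of $\mathcal B_\iota$, we have $L_\nu V(h)\neq0$ for all $\nu\in\mathcal N_\iota$ and all $h\in[-\frac12,\frac12]$.
\end{lemm}

\begin{proof}
For each $\nu$ the condition is open. We show that it is dense.

Approximate $2\cos(\nu\cdot\Psi_h^{-1})$ and $-2\sin(\nu\cdot\Psi_h^{-1})$, uniformly on $[-\frac12,\frac12]\times\T^d$, by real trigonometric polynomials with coefficients polynomial in $h$. Let $P$ and $P'$ be the components in $\mathcal B_\iota$ of these approximations. Then $L_\nu P$ and $L_\nu P'$ are uniformly close to $1$ and $i$.

Hence, for each $h$, the equation $L_\nu(V+xP+x'P')(h)=0$ has a unique solution $(x,x')\in\R^2$. This solution is a Lipschitz function of $h$, so it ranges over a null subset of the plane. Any small $(x,x')$ outside this set gives the required perturbation.
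\end{proof}

\subsection{Choice of the parameters}

We make four successive choices.

\medskip

\noindent{\bf 1.} Choose $V^0\in\mathcal B_0$, of norm at most $1$, as in Lemma \ref{lem.generic}. This determines $\widehat W_h(\nu)=h^2L_\nu V^0(h)$ for $\nu\in\mathcal N_0$, whatever the later choices are.

\medskip

\noindent{\bf 2.} The real $h$ for which $w(h)$ is resonant are dense, since they include $-\om_2+\om_1\Q$. Pick a sequence of distinct such points $x_m\in(-\frac12,\frac12)\setminus\{0\}$ that tends to $0$ and takes both signs infinitely often. Let $\nu_m\in\mathcal N_0$ be a resonance of $w(x_m)$. The function $\nu_m\cdot\varpi(h)$ does not depend on $b$, and it vanishes at $x_m$. So there are open intervals $Z_m\ni x_m$, with disjoint closures contained in $(-\frac12,\frac12)\setminus\{0\}$, such that
\begin{equation}\label{eq.zone}
|\widehat W_h(\nu_m)|>R_0|\nu_m\cdot\varpi(h)|\qquad\text{for }h\in Z_m .
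\end{equation}

\noindent{\bf 3.} The complement of $\{0\}\cup\bigcup Z_m$ in $[-\frac12,\frac12]$ is a countable union of compact intervals $J$. Each of them is at positive distance from $0$ and from the union of the others. Take $b^J\in\mathcal G$ equal to $1$ on $J$, and equal to $0$ at the origin and on the other intervals. Let $G^J$, $F^J$ be given by Theorem \ref{theo.flows}(ii).

Choose real numbers $t_J$ with $\om_4+t_J\in\om_1\Q$. We take them so small that the series
$$b=\sum t_Jb^J,\qquad G=\sum t_JG^J,\qquad F=\sum t_JF^J$$
converge, the last one in the Lipschitz norm, with $|G|,|F|\leq1$. Then \eqref{eq.cohom} holds and $b(0)=0$. On each $J$, the ratio $\varpi_4(h)/\varpi_1(h)$ is rational. Thus
\begin{equation}\label{eq.lock}
\varpi(h)\text{ is resonant whenever }0<|h|\leq\tfrac12\text{ and }h\notin\textstyle\bigcup Z_m .
\end{equation}

\noindent{\bf 4.} The maps $\Psi_h$ are now fixed. Choose $V^1\in\mathcal B_1$, of norm at most $1$, as in Lemma \ref{lem.generic}, and put $V=V^0+V^1$. Then
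\begin{equation}\label{eq.all}
\widehat W_h(\nu)\neq0\qquad\text{for all }\nu\neq0\text{ and }0<|h|\leq\tfrac12 .
\end{equation}

\subsection{End of the proof}

Let $0<|h|\leq\frac12$.

If $\varpi(h)$ is non-resonant, then $h$ lies in some $Z_m$, by \eqref{eq.lock}. By \eqref{eq.zone} and Lemma \ref{lem.escape}(b), every orbit of energy $h$ leaves $\mathcal U$ in both time directions.

If $\varpi(h)$ is resonant, we use \eqref{eq.all} and Lemma \ref{lem.escape}(a). The points of energy $h$ whose forward or backward orbit stays in $\mathcal U$ lie over a null set of angles $\theta$.

The set of all points with a half-orbit in $\mathcal U$ is compact. By Fubini's theorem, its image under $(\theta,r)\mapsto(\theta,H(\theta,r))$ is null. This map is a submersion, because $\pa_rH$ is a positive multiple of $X_H(\theta)\neq0$, where $X_H$ stands for $X_h$ at $h=H(\theta,r)$. So the set itself is null, which is the first assertion of Theorem B.

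Finally, suppose that a KAM torus $\mathcal T\subset\mathcal U$ has energy $h\neq0$. By the above, $\nu\cdot\varpi(h)=0$ for some $\nu\neq0$. The angle $\nu\cdot\vartheta$ is a first integral of \eqref{eq.motion}, so it is constant on $\mathcal T$ by minimality. Since $\mathcal T$ is Lagrangian, it is then invariant under the Hamiltonian flow of $\nu\cdot\vartheta$, which is $(\vartheta,p)\mapsto(\vartheta,p-t\nu)$. This contradicts the compactness of $\mathcal T$, and Theorem B is proved.\hfill$\Box$

\begin{thebibliography}{FPSS}

\bibitem[CMS]{CMS} C. Carminati, S. Marmi, D. Sauzin, {\it There is only one KAM curve}, Nonlinearity 27 (2014), 2035--2062.

\bibitem[De]{De} A. Denjoy, {\it Sur les s\'eries de fractions rationnelles}, Bull. Soc. Math. France 52 (1924), 418--434.

\bibitem[EFK1]{EFK} L. H. Eliasson, B. Fayad, R. Krikorian, {\it Around the stability of KAM tori}, Duke Math. J. 164 (2015), 1733--1775.

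\bibitem[EFK2]{EFKp} L. H. Eliasson, B. Fayad, R. Krikorian, {\it KAM-tori near an analytic elliptic fixed point}, Regul. Chaotic Dyn. 18 (2013), 801--831.

\bibitem[FF]{FF} G. Farr\'e, B. Fayad, {\it Instabilities of invariant quasi-periodic tori}, J. Eur. Math. Soc. 24 (2022), 4363--4383.

\bibitem[Fa]{Fa} B. Fayad, {\it Lyapunov unstable elliptic equilibria}, J. Amer. Math. Soc. 36 (2023), 81--106; arXiv:1809.09059.

\bibitem[FK]{FK} B. Fayad, R. Krikorian, {\it Some questions around quasi-periodic dynamics}, Proc. ICM 2018; arXiv:1809.10375.

\bibitem[FPSS]{FPSS} B. Fayad, J. Paradela, M. Saprykina, T. M. Seara, {\it On the density of Lyapunov unstable elliptic equilibria}, arXiv:2609.03722.

\bibitem[FS]{FS} B. Fayad, M. Saprykina, {\it Isolated elliptic fixed points for smooth Hamiltonians}, Contemp. Math. 692 (2017), 67--82.

\bibitem[Fo]{Fo} F. Forstneri\v c, {\it Noncritical holomorphic functions on Stein manifolds}, Acta Math. 191 (2003), 143--189.

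\bibitem[Ga]{Ga} M. Garay, {\it The Herman conjecture}, arXiv:1206.1245.

\bibitem[GvS]{GvS} M. Garay, D. van Straten, {\it The Herman invariant tori conjecture}, arXiv:1909.06053.

\bibitem[He]{He} M. Herman, {\it Some open problems in dynamical systems}, Proc. ICM 1998, Doc. Math., Extra Vol. II, 797--808.

\bibitem[Kr]{Kr} R. Krikorian, {\it On the divergence of Birkhoff normal forms}, Publ. Math. IH\'ES 135 (2022), 1--181.

\bibitem[MS]{MS} S. Marmi, D. Sauzin, {\it A quasianalyticity property for monogenic solutions of small divisor problems}, Bull. Braz. Math. Soc. 42 (2011), 45--74.

\bibitem[Mo]{Mo} J. Moser, {\it Convergent series expansions for quasi-periodic motions}, Math. Ann. 169 (1967), 136--176.

\bibitem[Py]{Py} A. S. Pyartli, {\it Diophantine approximations on submanifolds of Euclidean space}, Funct. Anal. Appl. 3 (1969), 303--306.

\bibitem[R\"u]{Ru} H. R\"ussmann, {\it \"Uber die Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung}, Math. Ann. 169 (1967), 55--72.

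\bibitem[Tr]{Tr} F. Trujillo, {\it Quasi-analytic properties of the KAM curve}, arXiv:1912.13102.

\bibitem[Wo]{Wo} J. Wolff, {\it Sur les s\'eries $\sum A_k/(z-\alpha_k)$}, C. R. Acad. Sci. Paris 173 (1921).

\end{thebibliography}

\end{document}
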